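\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\UU}{\mathcal U}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\title{The security of Goldreich's pseudorandom generator\\
and sparse learning parity with noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

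\begin{abstract}
Goldreich's generator applies a fixed predicate to randomly chosen tuples
of seed bits. Its pseudorandomness at polynomial stretch is a widely used
assumption in cryptography and learning theory. We show that this
assumption follows from the hardness of sparse learning parity with noise
(LPN) at an inverse-polynomial noise rate. For an explicit predicate of
constant arity, we turn $O(n^s)$ noisy sparse equations into $n^s$
noiseless outputs of the generator, on a uniformly random hypergraph and
with the same secret. Consequently, if sparse LPN is hard, then
Goldreich's function with this predicate is one-way, and the local
generator assumption of Daniely and Vardi holds.
\end{abstract}

\section{Introduction}

There are two standard ways to hide $n$ bits behind many local
observations. In sparse LPN, each observation is the parity of a few
randomly chosen bits, and it is occasionally flipped. In Goldreich's
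generator \cite{Goldreich}, each observation is a fixed nonlinear
function of a few randomly chosen bits, and it is never flipped. In both
cases it is conjectured that $n^s$ observations look random to every
efficient algorithm, provided that the arity is large enough in terms of
$s$ and, in the second case, that the function is well chosen. The two
conjectures are supported by similar evidence, but they have been used
as separate assumptions. Can the security of Goldreich's generator be
derived from the hardness of noisy linear equations?

A count shows what stands in the way. Among $n^s$ equations with noise
rate $n^{-\delta}$, about $n^{s-\delta}$ are wrong. This can be far more
than the number of bits in the seed, and a reduction has no means of
telling which equations are the wrong ones. Nevertheless, it has to
produce $n^s$ values of a nonlinear function without a single mistake.
Nor may it arrange the variables in a convenient pattern, because the
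tuples in Goldreich's generator are independent and uniform.
Theorem~\ref{thm:main} shows that all this can be done, with only a
constant-factor loss in the number of samples.

The proof rests on the observation that an error which cannot be located
can still be copied. By adding equations along shared variables, we can
make the error of one equation reappear on a fresh set of variables. For
a suitable predicate, the copies can be placed so that they undo the
effect of the original error. A wrong output then requires many
simultaneous errors.

The predicate is designed for this purpose, and its arity is a large
constant. We do not know whether the conclusion holds for the XOR--MAJ
predicate of Applebaum and Lovett \cite{AL}, or whether a constant noise
rate would suffice.

\paragraph{A short history of the two assumptions.}
Goldreich \cite{Goldreich} proposed his function in 2000, with $n$
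outputs, as a candidate one-way function. Versions with many more outputs
became the main candidates for pseudorandom generators of constant
locality and polynomial stretch. Such generators are used for secure
computation with constant overhead \cite{IKOS} and for
indistinguishability obfuscation \cite{JLS}. Daniely and Vardi \cite{DV}
derived a long list of hardness results in learning theory from the
assumption that, for every polynomial stretch, Goldreich's generator on a
random hypergraph is secure for some predicate. The evidence for this
assumption has been of two kinds. There are lower bounds against
restricted classes of attacks \cite{OW,FPV,AL}, and there are reductions
from the one-wayness of the same family of functions, beginning with that
of Applebaum \cite{App13}. The survey \cite{AppSurvey} describes both. We
are not aware of an earlier proof of this assumption from the hardness of
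a different problem.

Sparse LPN goes back to Feige \cite{Feige} and Alekhnovich
\cite{Alekhnovich}, and was used for public-key encryption by Applebaum,
Barak and Wigderson \cite{ABW}. Applebaum, Ishai and Kushilevitz
\cite{AIK} used it to construct a local generator with linear stretch.
Their generator draws the noise from its seed and recycles the leftover
randomness with an extractor, so it is not of Goldreich's form. The
closest results at polynomial stretch are those of Ragavan, Vafa and
Vaikuntanathan \cite{RVV}, Bui, Couteau and Melissaris \cite{BCM}, and
Applebaum, Bui, Couteau and Melissaris \cite{ABCM}. They obtain from
sparse LPN local generators whose seed has a special nonuniform
distribution, and show that these can replace ordinary local generators
in several applications. In Theorem~\ref{thm:main} the seed is uniform
and the generator is Goldreich's own.

Several ingredients of the proof have appeared before. Adding equations
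that share variables is a classical operation, and Bresler and Harbuzova
\cite{BH} used it, with control of the resulting distribution, to relate
noisy parity problems of different orders. Golowich, Moitra and Rohatgi
\cite{GMR} produced dependent noise from independent noise in dense LPN
by taking linear combinations of samples. Rejection sampling is a
familiar way to reach a target distribution in an average-case reduction;
see Brennan, Bresler and Huleihel \cite{BBH}. Our predicate is built from
the tribes function of Ben-Or and Linial \cite{BL}.

\paragraph{Outline of the paper.}
The rest of this section defines the two problems and states the main
theorem. Section~\ref{sec:simulation} formulates the reduction as an
estimate in total variation, and Section~\ref{sec:consequences} gives the
consequences for one-wayness and learning. In Section~\ref{sec:sampling}
we explain how errors are copied and how one output of the generator is
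sampled. This depends on a cancellation property of the predicate, which
is proved in Section~\ref{sec:cancel}. Section~\ref{sec:final} assembles
the reduction and proves the theorem.

\subsection{The predicate and the main theorem}

Let $[n]_k$ be the set of ordered $k$-tuples of distinct elements of
$[n]=\{1,\ldots,n\}$, and let $(n)_k=n(n-1)\cdots(n-k+1)$ be its size.
Bits are added in $\F_2$. For $x\in\F_2^n$ and a tuple
$I=(I_1,\ldots,I_k)$, write
\[
 x_I=(x_{I_1},\ldots,x_{I_k}),\qquad x(I)=x_{I_1}+\cdots+x_{I_k}.
\]
Given a noise rate $\eta$ and a predicate $P:\F_2^d\to\F_2$, consider the
following laws of a single sample:
\begin{align*}
 \LL_{x,\eta}:&\quad (I,\,x(I)+e),
   && I\text{ uniform in }[n]_k,\quad e\sim\mathrm{Bernoulli}(\eta)
      \text{ independent of }I,\\
 \GG_x:&\quad (S,\,P(x_S)),
   && S\text{ uniform in }[n]_d,\\
 \UU_j:&\quad (I,\,b),
   && (I,b)\text{ uniform in }[n]_j\times\F_2.
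\end{align*}
A superscript will indicate the number of independent samples. The
\emph{advantage} of an algorithm in distinguishing two laws is the
absolute difference between its probabilities of accepting under them.

The \emph{$k$-sparse LPN problem} with $M$ samples is to distinguish
$\LL_{x,\eta}^M$, for a uniformly random $x$, from $\UU_k^M$. We call it
\emph{hard} if every probabilistic polynomial-time algorithm has
advantage $o(1)$. It is conjectured to be hard for $M=n^s$ and
$\eta=n^{-\delta}$ when $1<s<k/2$ and $\delta>0$ is small enough; see,
for example, \cite{BRT}. We take $\eta=\eta(n)$ to be rational and
computable in time polynomial in $n$. Rounding $n^{-\delta}$ down to $n$
binary digits has an exponentially small effect on the samples.

\emph{Goldreich's generator} with $m$ outputs is the map
$x\mapsto(P(x_{S_1}),\ldots,P(x_{S_m}))$, where the tuples
$S_1,\ldots,S_m\in[n]_d$ are independent, uniform and public. The
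advantage of an algorithm against it is its advantage in distinguishing
$\GG_x^m$, for a uniformly random $x$, from $\UU_d^m$. We call the
generator \emph{pseudorandom} if this is $o(1)$ for every probabilistic
polynomial-time algorithm.

We now define the predicate. For integers $k\ge3$ and $t\ge1$, put
\begin{equation}\label{eq:parameters}
 w=(2k+1)t,\qquad h=2kwt+1,\qquad r=1+hw,\qquad d=k+2k(k-1)hw.
\end{equation}
Divide the $d$ input positions into $r$ \emph{blocks}. Block $0$ has $k$
positions, and for $i\in[h]$ and $j\in[w]$, block $(i,j)$ has $2k(k-1)$
positions. The blocks $(i,1),\ldots,(i,w)$ form \emph{tribe} $i$. For
$\xi\in\F_2^d$, let $u(\xi)\in\F_2^r$ list the parities of $\xi$ on the
blocks. Define
\begin{equation}\label{eq:predicate}
 T(u)=\bigvee_{i=1}^h\bigwedge_{j=1}^w u_{ij},\qquad
 F(u)=u_0+T(u),\qquad P_{k,t}(\xi)=F(u(\xi)).
\end{equation}
Because of the term $u_0$, the function $F$ takes each of its two values
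on exactly half of $\F_2^r$. From now on $P=P_{k,t}$.

\begin{theorem}[Security from sparse LPN]\label{thm:main}
Fix $k\ge3$, $s>1$, $\delta>0$, $c>0$ and an integer $t\ge(s+c)/\delta$.
Let $m=\lceil n^s\rceil$ and $0<\eta\le n^{-\delta}$. There is a constant
$C=C(k,t)$ with the following property. If a polynomial-time algorithm
has advantage $\alpha(n)$ against Goldreich's generator with predicate
$P_{k,t}$ and $m$ outputs, then a polynomial-time algorithm has advantage
at least
\[
 \alpha(n)-n^{-c}
\]
for $k$-sparse LPN with $Cm$ samples and noise rate $\eta$, for all large
$n$. In particular, if this LPN problem is hard, then the generator is
pseudorandom.
\end{theorem}

With constant arity and a random hypergraph, the advantage against the
generator cannot be negligible, since two of the tuples coincide with
inverse-polynomial probability. The theorem concerns the advantage
averaged over the hypergraph, as in \cite{App13,DV}. It does not give
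negligible advantage for a typical fixed hypergraph, or the
subexponential security used in \cite{JLS}.

\section{Simulating the generator}\label{sec:simulation}

The theorem comes from an unconditional statement about distributions.
Throughout the paper $k$ and $t$ are fixed, and we write
\begin{equation}\label{eq:constants}
 L=2kr,\qquad R=2^r,\qquad \gamma=(L\eta)^{t+1}.
\end{equation}
Here $L$ will bound the number of equations used in one attempt to
produce an output, and $\gamma$ will bound the probability that more than
$t$ of them are wrong.

\begin{proposition}[Simulation in total variation]\label{prop:simulation}
Let $n\ge d^2$, $m\ge n$, $0<\eta\le1/(4LR)$ and $M=16LRm$. There is a
randomized algorithm $\Red$, running in time polynomial in $n$, $m$ and
the bit length of $\eta$, such that for every $x\in\F_2^n$,
\begin{equation}\label{eq:simulation}
 \TV\bigl(\Red(\LL_{x,\eta}^M),\,\GG_x^m\bigr)\le\varepsilon,
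 \qquad
 \TV\bigl(\Red(\UU_k^M),\,\UU_d^m\bigr)\le\varepsilon,
\end{equation}
where $\varepsilon=Rm\gamma+3ne^{-m/n}$.
\end{proposition}

The algorithm is given $n$, $m$ and $\eta$, but it knows neither $x$ nor
which of the two laws produced its input.

\begin{remark}
The same $x$ appears on both sides of the first estimate. Thus an
algorithm that recovers the seed of Goldreich's generator with
probability $p$ recovers the secret of sparse LPN with probability at
least $p-\varepsilon$, whatever the distribution of the secret. The
hardness of seed recovery therefore needs only the search version of
sparse LPN.
\end{remark}

Before turning to the proof, we record what follows from
Theorem~\ref{thm:main}.

\section{One-wayness, learning and the length of the output}
\label{sec:consequences}

Goldreich's original conjecture concerned inversion with $n$ outputs. For
our predicate and a random hypergraph, this case is covered as well.

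\begin{corollary}[One-wayness]\label{cor:oneway}
Suppose that $k$-sparse LPN with $n^{s'}$ samples and noise rate
$n^{-\delta}$ is hard. Let $1<s<s'$ and $t>s/\delta$. For every
efficiently computable $m$ with $n\le m\le\lceil n^s\rceil$, the
generator with predicate $P_{k,t}$ and $m$ outputs is pseudorandom.
Moreover, every polynomial-time algorithm finds a preimage of its output
with probability $o(1)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $c=\delta t-s$. Since
$C\lceil n^s\rceil\le n^{s'}$ for large $n$, and since samples may be
discarded, the first claim follows.

The number of seed bits that occur in none of $S_1,\ldots,S_n$ has mean
$n(1-d/n)^n=(e^{-d}+o(1))n$, and replacing one tuple changes it by at
most $d$. By the bounded differences inequality, it is at least
$e^{-d}n/2$ with probability $1-o(1)$. On this event the first $n$
outputs take at most $2^{n-e^{-d}n/2}$ values. Hence a uniform string of
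length $m$ has a preimage with probability $o(1)$. The test that runs an
inversion algorithm and checks its answer therefore accepts $\UU_d^m$
with probability $o(1)$. By pseudorandomness, it also accepts the output
of the generator with probability $o(1)$.
\end{proof}

Daniely and Vardi \cite[Assumption~2.1]{DV} assume that for every $s>1$
there is a predicate of constant arity for which every polynomial-time
algorithm has advantage at most $1/3$ against the generator with $n^s$
outputs. Corollary~\ref{cor:oneway} supplies such a predicate. Combining
it with the theorems in \cite[Section~3]{DV} gives the following.

\begin{corollary}[Hardness of learning]\label{cor:learning}
Suppose that for every $s>1$ there are $k\ge3$ and $\delta>0$ such that
$k$-sparse LPN with $n^s$ samples and noise rate $n^{-\delta}$ is hard.
Then the assumption of Daniely and Vardi holds. In particular, for every
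$q(n)\to\infty$ and $\beta>0$, no efficient algorithm, proper or
improper,
\begin{enumerate}
\item learns DNF formulas with $q(n)$ terms, or intersections of $q(n)$
halfspaces, on $\{0,1\}^n$;
\item learns depth-$3$ ReLU networks with $n^\beta$ hidden neurons under
the standard Gaussian distribution;
\item learns depth-$3$ Boolean circuits or deterministic finite automata
of size $n^\beta$ under the uniform distribution.
\end{enumerate}
\end{corollary}

Hardness of learning DNF formulas was previously derived from sparse LPN
in \cite{BCM}. The point of Corollary~\ref{cor:learning} is that every
consequence of the assumption in \cite{DV} now transfers with no change
in its proof.

\begin{remark}
If sparse LPN is hard in the whole conjectured range, then for every
$s<k/2$ the generator with predicate $P_{k,t}$ and $n^s$ outputs is
pseudorandom for large $t$. The exponent $k/2$ cannot be increased. Indeed, when
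$m/n^{k/2}\to\infty$, the number of disjoint pairs of tuples that agree
on block $0$ tends to infinity in probability. A typical seed has
$n/2+o(n)$ ones. Given such a seed and the indices in block $0$ of each
tuple, the values of $T$ are independent and equal one with probability
$p+o(1)$, where $p=1-(1-2^{-w})^h\ne1/2$. The two outputs in a pair
therefore agree with probability $1/2+(1-2p)^2/2+o(1)$, and counting
agreements distinguishes the generator from $\UU_d^m$.
\end{remark}

\section{From noisy equations to exact outputs}\label{sec:sampling}

In this section we produce one output of the generator. We work with an
\emph{ideal source} of equations. When it is queried at $v\in[n]$, it
returns a new independent sample $(I,b)$ conditioned on $I_1=v$. The
sample is drawn from $\LL_{x,\eta}$ in the \emph{planted case} and from
$\UU_k$ in the \emph{null case}. In Section~\ref{sec:final} we replace
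this source by a finite list. We assume throughout that $n\ge d^2$ and
$0<\eta\le1/(4LR)$.

\paragraph{Outline of the proof.}
We could fill each block of a tuple $S$ with the indices of several
equations and add their right-hand sides. This would give a guess $g$ for
the vector $u(x_S)$ of block parities. The answer $F(g)$ would be wrong
with probability of order $\eta$, because at some points $g$ a single
flip changes $F$. We need to improve this to order $\eta^{t+1}$.

Consider one tribe whose guessed values are $(0,1,\ldots,1)$. An error in
the first block turns its conjunction from $0$ into $1$. Suppose, however,
that every error in the first block is copied into $t$ of the other
blocks. Then the error that turns the zero into a one also turns $t$ of
the ones into zeros. To change the conjunction, each of these copies must
be cancelled by a further error, and $t+1$ errors are needed in all.

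Where the copies should go depends on the guess, which we learn only
after the tuple has been built. We therefore choose a target
$z\in\F_2^r$ first, place the copies as $z$ requires, and keep the tuple
only if the guess turns out to be $z$. This happens with constant
probability. The selection could bias the law of $S$, and even a relative
bias of order $\eta$ would be too large for $n^s$ samples. We remove the
bias exactly by solving a linear system for the law of $z$.

\subsection{Copying errors}

Cut each block $(i,j)$ into a first and a second \emph{half}, each with
$k(k-1)$ positions. We fill the blocks with indices one at a time, and
say that an equation \emph{belongs} to the block that is being filled
when it is requested. Block $0$ comes first. To fill it, we query the
source at a uniformly random index and call the answer $E_0$. Its $k$
indices fill the block, and its right-hand side is the guess $g_0$. A
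half of any other block is filled in one of two ways.

\medskip
\noindent\textbf{A free half.}
Query the source at $k-1$ independent uniform indices. Fill the half, in
order, with all $k(k-1)$ indices of the equations received. The guess for
the half is the sum of their right-hand sides.

\medskip
\noindent\textbf{A half tied to $E$.}
Here $E=(I,b)$ is an equation that belongs to an earlier block. Query the
source at $I_1,\ldots,I_k$, receiving
$(J^1,b^1),\ldots,(J^k,b^k)$ with $J^a_1=I_a$. Fill the half, in order,
with the last $k-1$ indices of each $J^a$. The guess for the half is
$b+b^1+\cdots+b^k$.

\medskip
The guess $g_B$ for a block $B\ne0$ is the sum of the guesses for its
halves. A \emph{plan} specifies an order of the blocks, starting with
$0$, and says for each half whether it is free or to which equation it is
tied. In a plan, an equation is named by its place in the sequence of
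requests. Thus a plan is a finite object that does not depend on $n$, on
$x$, or on the answers of the source. At most $2k$ equations belong to
each block, so a plan uses at most $L$ equations.

For a vector $e=(e_E)$ of bits indexed by the equations of a plan, define
$\Delta(e)\in\F_2^r$ by
\begin{equation}\label{eq:Delta}
 \Delta_B(e)=\sum_{E\text{ belongs to }B}e_E
   +\sum_{\text{tied halves }H\text{ of }B}e_{E(H)},
\end{equation}
where $E(H)$ is the equation to which $H$ is tied.

\begin{lemma}\label{lem:plan}
Running a plan produces a tuple $S\in[n]^d$ and a guess $g\in\F_2^r$ with
the following properties.
\begin{enumerate}
\item[(a)] In both cases, $S$ equals each element of $[n]_d$ with the same
probability $\pi/(n)_d$. The number $\pi$ lies in $[1/2,1]$ and is an
explicit function of $n$ and the plan.
\item[(b)] In the planted case, $g=u(x_S)+\Delta(e)$, where the bits $e_E$
are independent $\mathrm{Bernoulli}(\eta)$ variables, and $e$ is
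independent of $S$.
\item[(c)] In the null case, $g$ is uniform and independent of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the number of equations requested for tied halves, and let $q$
be the number of all other equations, so that $(k-1)p+kq=d$. By induction
along the plan, every index of every equation appears in $S$ at a
position determined by the plan. Prescribing $S\in[n]_d$ is therefore the
same as prescribing the index tuples of all the equations. Each
prescribed tuple has distinct entries. For a tied half this is because
the first index sits in an earlier block and the others sit in the
current one. Given the previous equations, the prescribed tuple occurs
with probability $1/(n-1)_{k-1}$ for a tied half and $1/(n)_k$ otherwise.
This proves (a) with
\[
 \pi=\frac{(n)_d}{\bigl((n-1)_{k-1}\bigr)^p\bigl((n)_k\bigr)^q}
 \ge\frac{(n)_d}{n^d}\ge1-\frac{d^2}{2n}\ge\frac12.
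\]
Also $\pi\le1$, since $\pi=\Pp(S\in[n]_d)$.

The queries never depend on right-hand sides. Hence the noise bits in the
planted case, and the right-hand sides in the null case, are independent
of each other and of all the indices.

For (b), the guess for block $0$ or for a free half is its parity plus
the noise bits of its own equations. For a half tied to $E=(I,b)$, write
$e^a$ for the noise bit of $(J^a,b^a)$. Then
\[
 b+\sum_{a=1}^k b^a
 =x(I)+e_E+\sum_{a=1}^k\Bigl(x_{I_a}+\sum_{l=2}^k x_{J^a_l}+e^a\Bigr)
 =\sum_{a=1}^k\sum_{l=2}^k x_{J^a_l}+\sum_{a=1}^k e^a+e_E .
\]
The double sum is the parity of the half. Adding the two halves of each
block gives (b).

For (c), the right-hand side of an equation that belongs to $B$ occurs
exactly once in $g_B$ and does not occur in the guess for any earlier
block. So $g_B$ is uniform given $S$ and all earlier guesses.
\end{proof}

The next statement is the only place where the particular form of $T$ is
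used. We prove it in Section~\ref{sec:cancel}.

\begin{proposition}[Cancellation of errors]\label{prop:cancel}
For every $z\in\F_2^r$ there is a plan whose map $\Delta=\Delta^z$ in
\eqref{eq:Delta} satisfies
\begin{equation}\label{eq:cancel}
 F\bigl(z+\Delta^z(e)\bigr)=F(z)
 \qquad\text{whenever at most $t$ of the bits $e_E$ equal one.}
\end{equation}
\end{proposition}

Fix such a plan for each $z$, and let $\pi_z$ be its number $\pi$ from
Lemma~\ref{lem:plan}.

\subsection{Removing the bias}

For independent $\mathrm{Bernoulli}(\eta)$ bits $e_E$, define the
stochastic matrix
\[
 K(z,u)=\Pp\bigl(z+\Delta^z(e)=u\bigr),\qquad z,u\in\F_2^r.
\]
The probability that more than $t$ of the bits equal one is at most
$\binom L{t+1}\eta^{t+1}\le\gamma$. By \eqref{eq:cancel},
\begin{equation}\label{eq:K-error}
 \sum_{u:\,F(u)\ne F(z)}K(z,u)\le\gamma\qquad\text{for every }z.
\end{equation}
The columns of $K$ need not sum to one, since different targets use
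different plans. We compensate for this in the choice of the target.

\begin{lemma}\label{lem:weights}
There is a probability measure $\mu$ on $\F_2^r$ such that
\begin{equation}\label{eq:weights}
 \sum_z\mu(z)K(z,u)=\frac1R\qquad\text{for every }u\in\F_2^r.
\end{equation}
It can be computed in time polynomial in the bit length of $\eta$, and it
satisfies $|\mu(F=1)-1/2|\le\gamma$.
\end{lemma}

\begin{proof}
Since $\Delta^z(0)=0$, we have $K(z,z)\ge1-L\eta$. Each row of
$\mathrm{Id}-K$ therefore has $\ell^1$ norm at most $2L\eta\le1/(2R)$,
and $\|y(\mathrm{Id}-K)\|_1\le\|y\|_1/(2R)$ for every row vector $y$. In
particular, $K$ is invertible. Let $\nu$ be the row vector with all
entries $1/R$, and put
\[
 \mu=\nu K^{-1}=\sum_{j\ge0}\nu(\mathrm{Id}-K)^j.
\]
Then \eqref{eq:weights} holds. We have
$\|\mu-\nu\|_1\le1/(2R-1)\le1/R$, so the entries of $\mu$ are
nonnegative. Summing \eqref{eq:weights} over $u$ shows that they add up
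to one. The matrix $K$ has constant size, and its entries are fixed
polynomials in $\eta$, so $\mu$ can be computed exactly.

Finally, draw $z$ from $\mu$ and then $u$ from $K(z,\cdot)$. By
\eqref{eq:weights}, $u$ is uniform, and so $F(u)$ is a uniform bit. By
\eqref{eq:K-error}, $F(z)\ne F(u)$ with probability at most $\gamma$.
\end{proof}

A \emph{trial} now consists of three steps.
\begin{enumerate}
\item Draw $z$ from $\mu$.
\item Run the plan for $z$, obtaining $S$ and $g$. Independently, toss a
coin with success probability $1/(2\pi_z)$.
\item \emph{Accept} if the entries of $S$ are distinct, the coin succeeds
and $g=z$. On acceptance, output $(S,F(z))$.
\end{enumerate}
The coin makes up for the fact that the chance of a repeated index
depends on the plan.

\begin{lemma}\label{lem:trial}
In both cases a trial accepts with probability exactly $1/(2R)$. Given
acceptance, the law of its output is within total variation distance
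$R\gamma$ of $\GG_x$ in the planted case, and of $\UU_d$ in the null
case.
\end{lemma}

\begin{proof}
Fix $z\in\F_2^r$ and $S\in[n]_d$, and let $A(z,S)$ be the event that the
trial draws $z$, builds $S$ and accepts.

In the planted case, put $u=u(x_S)$. By Lemma~\ref{lem:plan}(b), the
condition $g=z$ says that $z+\Delta^z(e)=u$, and $e$ is independent of
the tuple. Using Lemma~\ref{lem:plan}(a), we get
\begin{equation}\label{eq:joint}
 \Pp\bigl(A(z,S)\bigr)
 =\mu(z)\cdot\frac{\pi_z}{(n)_d}\cdot\frac1{2\pi_z}\cdot K(z,u)
 =\frac{\mu(z)K(z,u)}{2\,(n)_d}.
\end{equation}
By \eqref{eq:weights}, the sum over $z$ is $1/(2R\,(n)_d)$ for every $S$.
Thus the trial accepts with probability $1/(2R)$, and the accepted tuple
is exactly uniform in $[n]_d$. Given acceptance and $S$, the probability
that the output bit $F(z)$ differs from $P(x_S)=F(u)$ is
\[
 R\sum_{z:\,F(z)\ne F(u)}\mu(z)K(z,u)\le R\gamma,
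\]
because $K(z,u)\le\gamma$ for every $z$ in this sum, by
\eqref{eq:K-error}.

In the null case, Lemma~\ref{lem:plan}(c) replaces $K(z,u)$ in
\eqref{eq:joint} by $1/R$. The trial again accepts with probability
$1/(2R)$. Given acceptance, $S$ is uniform, $z$ has law $\mu$, and the
two are independent. By Lemma~\ref{lem:weights}, the law of $F(z)$ is
within $\gamma$ of uniform.
\end{proof}

\section{Proof of the cancellation property}\label{sec:cancel}

Fix $z\in\F_2^r$. We call a block $B\ne0$ a \emph{zero} or a \emph{one}
according to the value of $z_B$. Given a plan and a vector $e$, we call
an equation $E$ \emph{wrong} if $e_E=1$. A tribe is \emph{clean} if no
wrong equation belongs to any of its blocks. Write
\[
 u=z+\Delta(e),\qquad e_0=e_{E_0},\qquad
 o_B=\sum_{E\text{ belongs to }B}e_E.
\]
Since $u_0=z_0+e_0$, the identity \eqref{eq:cancel} is equivalent to
\begin{equation}\label{eq:goal}
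 T(u)=T(z)+e_0.
\end{equation}
The plan thus has two tasks. It must preserve the value of $T$ when $E_0$
is correct, and reverse it when $E_0$ is wrong. We use the first halves
of the blocks for the first task and the second halves for the second.
Every half that is not explicitly tied below is free.

\begin{lemma}\label{lem:zero}
If $T(z)=0$, there is a plan for which \eqref{eq:goal} holds whenever at
most $t$ equations are wrong.
\end{lemma}

\begin{proof}
Tie the second half of every zero to $E_0$. Since $T(z)=0$, every tribe
contains a zero. In each tribe with at most $t$ zeros, choose one of them
and call it the \emph{guard}. Its first half is free, so $2k-1$ equations
belong to it. The tribe has at least $w-t=2kt$ ones. Assign $t$ of these
to each equation of the guard, using no block twice, and tie the first
half of each assigned block to its equation. Fill block $0$ first, then
the guards, and then all other blocks. This is a valid plan, and every
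tie in a first half stays within a tribe.

\emph{Suppose $e_0=0$.} We must show that every tribe contains a block
with $u_B=0$. In a tribe with more than $t$ zeros, all first halves are
free, so $u_B=z_B+o_B$. At most $t$ of the bits $o_B$ equal one, and some
zero keeps its value.

Now consider a tribe with a guard $G$, and assume that $u_B=1$ throughout
the tribe. Since $u_G=o_G$, some equation $E$ belonging to $G$ is wrong.
For each of the $t$ blocks $B$ assigned to $E$,
\[
 1=u_B=1+o_B+e_E=o_B,
\]
so a wrong equation belongs to $B$. Together with $E$ this makes $t+1$
wrong equations, a contradiction. Hence $T(u)=0$.

\emph{Suppose $e_0=1$.} At most $t-1$ other equations are wrong, and
there are $h\ge t$ tribes, so one of them is clean. In a clean tribe the
bits $o_B$ and the ties in the first halves contribute nothing to
\eqref{eq:Delta}. The ties to $E_0$ flip exactly the zeros. Thus $u_B=1$
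throughout this tribe, and $T(u)=1$.
\end{proof}

When $T(z)=1$, an error may destroy the only tribe that consists of ones.
We arrange that any such error creates $t$ new ones.

\begin{lemma}\label{lem:one}
If $T(z)=1$, there is a plan for which \eqref{eq:goal} holds whenever at
most $t$ equations are wrong.
\end{lemma}

\begin{proof}
After relabelling the tribes, we may assume that tribe $1$ consists of
ones. Leave its first halves free and tie its second halves to $E_0$.
Then $(2k-1)w$ equations belong to its blocks. There are $h-1=2kwt$ other
tribes. Assign $t$ of them to each of these equations, using no tribe
twice.

If tribe $i$ is assigned to an equation $E$, let $Z_i$ be the set of its
zeros, tie the first half of every block in $Z_i$ to $E$, and put
$f_i=e_E$. For tribe $1$ and for the unassigned tribes, put
$Z_i=\varnothing$ and $f_i=0$. For every $i$, choose a subset
$Y_i\subseteq Z_i$ with $\lfloor|Z_i|/2\rfloor$ elements. Tie the second
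half of a block $B$ in tribe $i$ to $E_0$ exactly when
$z_B\ne\one\{B\in Y_i\}$. For $i=1$ this agrees with the choice already
made. Fill block $0$ first, then tribe $1$, and then all other blocks.
By \eqref{eq:Delta}, every block $B$ in tribe $i$ satisfies
\begin{equation}\label{eq:one-case}
 u_B=z_B+o_B+f_i\one\{B\in Z_i\}+e_0\bigl(z_B+\one\{B\in Y_i\}\bigr).
\end{equation}

\emph{Suppose $e_0=0$.} If tribe $1$ is clean, then $u_B=1$ throughout
that tribe. Otherwise some wrong equation $E$ belongs to it. At most
$t-1$ other equations are wrong, so one of the $t$ tribes assigned to $E$
is clean. In that tribe $f_i=1$, and \eqref{eq:one-case} gives
$u_B=z_B+\one\{z_B=0\}=1$ for every block. In either case $T(u)=1$.

\emph{Suppose $e_0=1$.} Now \eqref{eq:one-case} becomes
\[
 u_B=\one\{B\in Y_i\}+f_i\one\{B\in Z_i\}+o_B.
\]
The sum of the first two terms is the indicator of $Y_i$ or of
$Z_i\setminus Y_i$, and each of these sets has at most $\lceil w/2\rceil$
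elements. At most $t-1$ of the bits $o_B$ equal one. So in every tribe
the number of blocks with $u_B=1$ is at most $\lceil w/2\rceil+t-1$. This
is less than $w$, because $w\ge2t$. Hence $T(u)=0$.
\end{proof}

Lemmas~\ref{lem:zero} and \ref{lem:one} together prove
Proposition~\ref{prop:cancel}.

\section{Completing the reduction}\label{sec:final}

It remains to repeat the trial and to answer its queries from the given
list of equations. We will use two standard Chernoff bounds. If $X$ is a
sum of independent random variables with values in $[0,1]$, then
$\Pp(X\ge2a)\le e^{-a/3}$ when its mean is at most $a$, and
$\Pp(X\le a/2)\le e^{-a/8}$ when its mean equals $a$.

\begin{proof}[Proof of Proposition~\ref{prop:simulation}]
Put $N=4Rm$, so that $M=4LN$. The algorithm $\Red$ runs $N$ trials. It
answers a query at $v$ with the first unused equation in its input whose
first index is $v$. It returns the outputs of the first $m$ accepting
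trials. If some query cannot be answered, or if fewer than $m$ trials
accept, it returns a fixed arbitrary list.

The following coupling applies in both the planted and the null case. For
each $v\in[n]$, take an infinite stack of independent equations
conditioned to have first index $v$. Independently, draw
$v_1,\ldots,v_M$ uniformly from $[n]$, and let the $j$th input equation
be the next one in stack $v_j$. This input has the required law, and it
contains the first $A_v\sim\mathrm{Bin}(M,1/n)$ equations of stack $v$.
Let the ideal source read the same stacks from the beginning, and use it
to run an infinite sequence of trials, with the same random choices as
$\Red$ in the first $N$. These ideal trials are independent and
identically distributed. By Lemma~\ref{lem:trial}, the outputs of the
first $m$ accepting ideal trials have a joint law within $Rm\gamma$ of
$\GG_x^m$ or of $\UU_d^m$, according to the case.

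Let $D_v$ be the number of queries at $v$ in the first $N$ ideal trials.
If $D_v\le A_v$ for every $v$, and at least $m$ of these trials accept,
then $\Red$ returns exactly those $m$ outputs.

A trial makes at most $L$ queries. Their joint law is invariant under
permutations of $[n]$, since they do not depend on right-hand sides.
Hence the expected number of queries at $v$ in one trial is at most
$L/n$. Thus $D_v/L$ is a sum of $N$ independent variables in $[0,1]$ with
total mean at most $N/n$, while $A_v$ has mean $4LN/n$. It follows that
\[
 \Pp(D_v>A_v)
 \le\Pp\Bigl(D_v\ge\frac{2LN}n\Bigr)+\Pp\Bigl(A_v\le\frac{2LN}n\Bigr)
 \le e^{-N/(3n)}+e^{-LN/(2n)}\le2e^{-m/n}.
\]
The number of accepting trials among the first $N$ is binomial with mean
$N/(2R)=2m$. It is less than $m$ with probability at most
$e^{-m/4}\le e^{-m/n}$.

Finally, $\Red$ makes $O(m)$ random choices, each with explicitly
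computable rational probabilities. Using polynomially many fair bits, all
of them can be simulated with total error at most $e^{-m}$. The sum of
the errors is at most
\[
 Rm\gamma+(2n+2)e^{-m/n}\le\varepsilon,
\]
which proves \eqref{eq:simulation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C=16LR$. For large $n$, the hypotheses of
Proposition~\ref{prop:simulation} hold with $m=\lceil n^s\rceil$ and
$\eta\le n^{-\delta}$. Since $\delta t\ge s+c$ and $s>1$,
\[
 \varepsilon\le2RL^{t+1}n^{s-\delta(t+1)}+3ne^{-n^{s-1}}
 =O(n^{-c-\delta}).
\]
Given an algorithm with advantage $\alpha(n)$ against the generator, run
it on the output of $\Red$. The first estimate in \eqref{eq:simulation}
holds for every $x$, and therefore also after averaging over a uniform
$x$. So the probability of accepting $\LL_{x,\eta}^{Cm}$ is within
$\varepsilon$ of the original probability of accepting $\GG_x^m$. By the
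second estimate, the same is true of $\UU_k^{Cm}$ and $\UU_d^m$. The
resulting advantage for sparse LPN is at least $\alpha(n)-2\varepsilon$,
and $2\varepsilon\le n^{-c}$ for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alekhnovich}
M. Alekhnovich, \emph{More on average case vs approximation complexity},
Proc. 44th IEEE Symposium on Foundations of Computer Science (2003),
298--307.

\bibitem{App13}
B. Applebaum, \emph{Pseudorandom generators with long stretch and low
locality from random local one-way functions}, SIAM J. Comput.
\textbf{42} (2013), no.~5, 2008--2037.

\bibitem{AppSurvey}
B. Applebaum, \emph{Cryptographic hardness of random local functions},
Comput. Complexity \textbf{25} (2016), no.~3, 667--722.
\href{https://eccc.weizmann.ac.il/report/2015/027/}{ECCC TR15-027}.

\bibitem{ABW}
B. Applebaum, B. Barak and A. Wigderson, \emph{Public-key cryptography
from different assumptions}, Proc. 42nd ACM Symposium on Theory of
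Computing (2010), 171--180.

\bibitem{ABCM}
B. Applebaum, D. Bui, G. Couteau and N. Melissaris,
\emph{Structured-seed local pseudorandom generators and their
applications}, APPROX/RANDOM 2025, LIPIcs \textbf{353}, Article~63.

\bibitem{AIK}
B. Applebaum, Y. Ishai and E. Kushilevitz, \emph{On pseudorandom
generators with linear stretch in $\mathrm{NC}^0$}, Comput. Complexity
\textbf{17} (2008), no.~1, 38--69.

\bibitem{AL}
B. Applebaum and S. Lovett, \emph{Algebraic attacks against random local
functions and their countermeasures}, SIAM J. Comput. \textbf{47} (2018),
no.~1, 52--79.

\bibitem{BL}
M. Ben-Or and N. Linial, \emph{Collective coin flipping, robust voting
schemes and minima of Banzhaf values}, Proc. 26th IEEE Symposium on
Foundations of Computer Science (1985), 408--416.

\bibitem{BRT}
A. Bogdanov, A. Rosen and K. Z. Tan, \emph{Sample efficient search to
decision for $k$LIN}, CRYPTO 2025.
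\href{https://eprint.iacr.org/2025/1469}{ePrint 2025/1469}.

\bibitem{BBH}
M. Brennan, G. Bresler and W. Huleihel, \emph{Reducibility and
computational lower bounds for problems with planted sparse structure},
Proc. 31st Conference on Learning Theory (2018), 48--166.

\bibitem{BH}
G. Bresler and A. Harbuzova, \emph{Average-case reductions for $k$-XOR
and tensor PCA}, preprint (2026).
\href{https://arxiv.org/abs/2601.19016}{arXiv:2601.19016}.

\bibitem{BCM}
D. Bui, G. Couteau and N. Melissaris, \emph{Structured-seed local
pseudorandom generators and their applications}, preprint (2024).
\href{https://eprint.iacr.org/2024/1027}{ePrint 2024/1027}.

\bibitem{DV}
A. Daniely and G. Vardi, \emph{From local pseudorandom generators to
hardness of learning}, Proc. 34th Conference on Learning Theory (2021).
\href{https://arxiv.org/abs/2101.08303}{arXiv:2101.08303}.

\bibitem{Feige}
U. Feige, \emph{Relations between average case complexity and
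approximation complexity}, Proc. 34th ACM Symposium on Theory of
Computing (2002), 534--543.

\bibitem{FPV}
V. Feldman, W. Perkins and S. Vempala, \emph{On the complexity of random
satisfiability problems with planted solutions}, SIAM J. Comput.
\textbf{47} (2018), no.~4, 1294--1338.
\href{https://arxiv.org/abs/1311.4821}{arXiv:1311.4821}.

\bibitem{Goldreich}
O. Goldreich, \emph{Candidate one-way functions based on expander
graphs}, Electronic Colloquium on Computational Complexity, Report
TR00-090 (2000).

\bibitem{GMR}
N. Golowich, A. Moitra and D. Rohatgi, \emph{On learning parities with
dependent noise}, preprint (2024).
\href{https://arxiv.org/abs/2404.11325}{arXiv:2404.11325}.

\bibitem{IKOS}
Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, \emph{Cryptography
with constant computational overhead}, Proc. 40th ACM Symposium on Theory
of Computing (2008), 433--442.

\bibitem{JLS}
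A. Jain, H. Lin and A. Sahai, \emph{Indistinguishability obfuscation from
well-founded assumptions}, Proc. 53rd ACM Symposium on Theory of
Computing (2021), 60--73.

\bibitem{OW}
R. O'Donnell and D. Witmer, \emph{Goldreich's PRG: evidence for
near-optimal polynomial stretch}, Proc. 29th IEEE Conference on
Computational Complexity (2014), 1--12.

\bibitem{RVV}
S. Ragavan, N. Vafa and V. Vaikuntanathan, \emph{Indistinguishability
obfuscation from bilinear maps and LPN variants}, Theory of Cryptography
Conference (2024).
\href{https://eprint.iacr.org/2024/856}{ePrint 2024/856}.

\end{thebibliography}
\end{document}
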